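# Computing the Shannon capacity of a graph is NP-hard

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that it is NP-hard to decide, given a graph $G$ and an integer $k$, whether the Shannon capacity $\Theta(G)$ is at least $k$. The main step converts every unsatisfiable 3-CNF formula into an exponentially large rank certificate over $\mathbb F_2$ for a graph of polynomial size. By spectral interpolation, the problem stays NP-hard when the independence numbers of any fixed number of strong powers are given. Interpolation also answers two questions of Lavi and Sason: the capacity can be first attained at any prescribed power, and it can be a non-integer rational.

## 1. Introduction

All graphs are finite and simple. In the strong product $G\boxtimes H$, two distinct pairs are adjacent if they are equal or adjacent in each coordinate. Write $G^j$ for the $j$th strong power and $\alpha$ for the independence number. The Shannon capacity [18] is

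$$\Theta(G)=\sup_{j\ge1}\alpha(G^j)^{1/j}.$$

### Previous results

The independence number is NP-hard. So is Haemers' minrank bound on $\Theta$ [9, 16], even approximately [4]. These facts do not imply that $\Theta$ is hard. For comparison, the Lovász number $\vartheta$ [14] also lies between two NP-hard parameters, yet it can be computed to any precision in polynomial time.

Alon and Lubetzky [1] proved that no fixed number of terms $\alpha(G^j)^{1/j}$ approximates $\Theta(G)$. They pointed out that estimating $\Theta$ was not even known to be NP-hard, and asked whether its threshold problem is decidable. Recent papers still list computability as open [10, 13]. To our knowledge, no hardness result was known for the capacity of an explicitly given graph, even for exact computation.

Alon and Lubetzky also noted that every known capacity was attained at the first power, at the second power, or never. Lavi and Sason [11] ask whether a capacity can be first attained at a higher power, and whether it can be a non-integer rational.

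### New results

**Theorem 1.** From a 3-CNF formula $\Phi$ in $n\ge2$ variables one can construct, in polynomial time, an integer $k$ and a graph $G$ on $O(n^{16})$ vertices, covered by $k$ cliques, such that:

- if $\Phi$ is satisfiable, then $\alpha(G)=\Theta(G)=k$;
- if $\Phi$ is unsatisfiable, then $\Theta(G)\le k-2^{-n}$.

Hence deciding whether $\Theta(G)\ge k$ is NP-hard. So is deciding whether $\Theta(G)$ exceeds a rational number given in binary.

The hardness persists when all short optimal codes are known.

**Theorem 2.** Fix $r\ge2$. From $\Phi$ one can construct, in polynomial time, a graph $X$ and a positive integer $m$ such that $\alpha(X^j)=m^j$ for all $1\le j<r$, and:

- if $\Phi$ is satisfiable, then $\Theta(X)=\alpha(X^r)^{1/r}=2m$;
- if $\Phi$ is unsatisfiable, then $\Theta(X)\le 2m-2^{-n}$.

In particular, some graph first attains its capacity at the $r$th power.

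**Corollary 3.** It is NP-hard to decide each of the following: whether $\Theta(X)=\alpha(X)$, whether $\Theta(X)=\vartheta(X)$, and whether $\Theta(X)$ is an integer. For every fixed $\varepsilon>0$, it is NP-hard to compute $\Theta(X)$ within additive error $2^{-|V(X)|^\varepsilon}$.

**Theorem 4.** There is a graph on 268 vertices with capacity $68/3$. More generally, for every rational $q$ and every sufficiently large integer $N$, some graph has capacity $q+N$.

We do not settle decidability, or the hardness of approximation within a constant factor.

### Method and credit

Our starting point is Zeiss's disproof of the Hedetniemi identity for Shannon capacity [20]. Zeiss uses the fractional Haemers bound over $\mathbb F_2$ on one piece of a graph and $\vartheta$ on another. He then merges them into a single multiplicative bound, using Vrana's interpolation [19].

Theorem 1 uses only the first of these bounds. Its new content is that this bound detects the unsatisfiability of every formula, and its proof (Sections 2–4) is self-contained. Theorems 2 and 4 use the full interpolation argument, with Zeiss's complementary pair of graphs.

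The graph in Theorem 1 is a consistency graph in the style of [8]. The use of all parity functions in Section 3 is inspired by work on exponential-length non-signalling PCPs [5, 7]. No result of those papers is needed.

## 2. A rank criterion

A *$d$-fitting matrix* for $G$ is a matrix $M$ over $\mathbb F_2$ with $d\times d$ blocks $M_{uv}$, for $u,v\in V(G)$. It must satisfy $M_{uu}=I_d$, and $M_{uv}=0$ for distinct nonadjacent $u,v$. The fractional Haemers bound [2, 3] is

$$h(G)=\inf_{d,M}\ \operatorname{rank}(M)/d.$$

An independent set of size $s$ in $G^j$ indexes an identity submatrix of order $sd^j$ in $M^{\otimes j}$. Thus $sd^j\le\operatorname{rank}(M)^j$, and so $\Theta(G)\le h(G)$.

We construct $M$ through its kernel, as in the duality between index codes and storage codes [15, 17].

**Lemma 5.** Let $\mathcal K\subseteq(\mathbb F_2^d)^{V(G)}$ be a subspace of codimension at most $\rho$. Suppose that, for every vertex $u$, each $\zeta\in\mathcal K$ that vanishes on all neighbours of $u$ also has $\zeta_u=0$. Then $h(G)\le\rho/d$.

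*Proof.* On $\mathcal K$, the map $\zeta\mapsto\zeta_u$ factors linearly through $\zeta\mapsto(\zeta_v)_{v\sim u}$. So there are matrices $M_{uv}$ with $\zeta_u+\sum_{v\sim u}M_{uv}\zeta_v=0$ for all $\zeta\in\mathcal K$. These relations are the block rows of a $d$-fitting matrix whose kernel contains $\mathcal K$. Its rank is at most $\rho$. ∎

## 3. Unsatisfiability as a matrix identity of bounded degree

Let $\Phi$ have variables $x_1,\dots,x_n$, with one to three literals in each clause. A *view* on $T\subseteq[n]$ is an assignment $a\in\mathbb F_2^T$ that satisfies every clause whose variables all lie in $T$. A restriction of a view is a view.

Write $x^S=\prod_{i\in S}x_i$, with $x^\varnothing=1$. Every function $\mathbb F_2^n\to\mathbb F_2$ has a unique expansion in these monomials, and degrees refer to that expansion.

**Lemma 6.** Suppose $\Phi$ is unsatisfiable. Put $d=2^{2n-1}$ and $d'=(1-2^{-n})d$. There are matrix-valued functions over $\mathbb F_2$ such that

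$$I_d=A(x)A(x)^{\mathsf T}+\sum_{F\subseteq[n],\,|F|\le3}N_F(x)\qquad\text{for all }x\in\mathbb F_2^n,\tag{1}$$

where:

- $A(x)$ is $d\times d'$, with entries of degree at most 4;
- $N_F(x)$ is $d\times d$, depends only on the variables in $F$, and vanishes at every view on $F$.

*Proof.* We describe how a satisfying assignment would place $d$ pigeons injectively into $d'$ holes.

*Cells.* A cell is a pair $(z,s)\in\mathbb F_2^n\times\mathbb F_2^n$. It is *lit* by $x$ if $s\cdot(x+z)=1$. Cells with $s=0$ are never lit.

*Holes.* For $s\ne0$, let $j(s)$ be the first nonzero coordinate of $s$. The holes are the unordered pairs

$$\{(z,s),\,(z+e_{j(s)},s)\},$$

where $e_j$ is the $j$th unit vector. They partition the cells with $s\neq0$, so there are $(2^n-1)2^{n-1}=d'$ holes. For every $x$, each hole contains exactly one lit cell.

*Pigeons.* The pigeons are the $d$ pairs $(z,\tau)\in\mathbb F_2^n\times\mathbb F_2^{n-1}$. Since $\Phi$ is unsatisfiable, we can fix for each $z$ a clause $\gamma_z$ that $z$ falsifies.

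If $x$ falsifies $\gamma_z$, leave the pigeon $(z,\tau)$ unplaced. Otherwise $x$ differs from $z$ on some variable of $\gamma_z$. Let $i=i(z,x)$ be the first such variable. Consider the two cells $(z,s)$ with $s_{-i}=\tau$, where $s_{-i}$ is $s$ with coordinate $i$ deleted. Their values $s\cdot(x+z)$ differ by $x_i+z_i=1$, so exactly one is lit. Place the pigeon in the hole containing that lit cell.

For fixed $x$, this cell determines $z$, then $i$, then $\tau$. So distinct placed pigeons use distinct lit cells, and hence distinct holes.

Let $A(x)$ be the pigeon–hole incidence matrix. Then $A(x)A(x)^{\mathsf T}$ is diagonal, with entry 1 at $(z,\tau)$ exactly when $x$ satisfies $\gamma_z$. Let $N_F(x)$ be diagonal, with entry 1 at $(z,\tau)$ exactly when $\gamma_z$ has variable set $F$ and $x$ falsifies $\gamma_z$. This gives (1), and $N_F$ has the stated properties.

Finally, the entry of $A(x)$ at pigeon $(z,\tau)$ and hole $\eta$ is

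$$\sum_{i}\mathbf 1[i(z,x)=i]\sum_{s:\ s_{-i}=\tau,\ (z,s)\in\eta}s\cdot(x+z).$$

Here $i$ ranges over the variables of $\gamma_z$, and the indicator is 0 when $x$ falsifies $\gamma_z$. The indicator depends on at most three coordinates of $x$, and the inner sum is affine in $x$. So the degree is at most 4. ∎

These matrices appear only in the analysis. The reduction never computes them.

## 4. Proof of Theorem 1

### 4.1 The graph

Let $\mathcal D$ and $\mathcal W$ be the families of subsets of $[n]$ of size at most 4 and at most 8, respectively. Both contain $\varnothing$. Introduce two kinds of labels, called *parts*:

- a part $(E,F)$ for each ordered pair $E,F\in\mathcal W$, with *scope* $E\cup F$;
- a part $\langle C,D\rangle$ for each ordered pair $C,D\in\mathcal D$, with scope $C\cup D$.

There are $k=|\mathcal W|^2+|\mathcal D|^2$ parts.

The vertices of $G$ are the pairs $(\pi,a)$, where $\pi$ is a part and $a$ is a view on its scope. Two vertices are adjacent if their views disagree on a common variable. The graph has at most $2^{16}k=O(n^{16})$ vertices and can be built in polynomial time.

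The vertices of each part form a clique, possibly empty. So $G^j$ is covered by $k^j$ cliques, and $\Theta(G)\le k$. If $\Phi$ has a satisfying assignment, its restrictions give an independent set with one vertex in each part. In that case $\alpha(G)=\Theta(G)=k$.

For the rest of this section, assume that $\Phi$ is unsatisfiable. We construct a subspace for Lemma 5 of codimension at most $(k-1)d+d'$.

### 4.2 The subspace

Take the matrices of Lemma 6, put $N_F=0$ for $|F|>3$, and expand

$$A(x)=\sum_{C\in\mathcal D}A_Cx^C,\qquad N_F(x)=\sum_{S\subseteq F}N_{F,S}\,x^S.$$

Write $B_D=A_D^{\mathsf T}$. Comparing coefficients in (1) gives, for each $S\in\mathcal W$,

$$\sum_{\substack{C,D\in\mathcal D\\ C\cup D=S}}A_CB_D+\sum_{\substack{F\in\mathcal W\\ F\supseteq S}}N_{F,S}=\begin{cases}I_d&\text{if }S=\varnothing,\\0&\text{otherwise.}\end{cases}\tag{2}$$

Let $\zeta\in(\mathbb F_2^d)^{V(G)}$. For a part $\pi$ and a subset $S$ of its scope, define

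$$\zeta_\pi[S]=\sum_b b^S\,\zeta_{(\pi,b)}\in\mathbb F_2^d.$$

The sum runs over the views $b$ on the scope of $\pi$, and is zero if there are none. Put

$$\begin{aligned}
\mu_E(S)&=\sum_{F\in\mathcal W}\zeta_{(E,F)}[S] &&(S\subseteq E\in\mathcal W),\\
\mu(S)&=\mu_S(S)&&(S\in\mathcal W),\\
\nu_{C,D}(S)&=\zeta_{\langle C,D\rangle}[S]&&(C,D\in\mathcal D,\ S\subseteq C\cup D),
\end{aligned}$$

and let $Z=\mu(\varnothing)$. Informally, $\mu_E(S)$ is a reading of "$x^SZ$" through the set of variables $E$. The parts $\langle C,D\rangle$ will store discrepancies between two readings.

For $F\in\mathcal W$, define $Y_F=Y_F^1+Y_F^2+Y_F^3$, where

$$\begin{aligned}
Y_F^1&=\sum_{S\subseteq F}N_{F,S}\,\mu(S),\\
Y_F^2&=\sum_{\substack{C,D\in\mathcal D\\ C\cup D=F}}A_CB_D\,\nu_{C,D}(C),\\
Y_C^3&=A_C\sum_{D\in\mathcal D}B_D\bigl(\mu(C\cup D)-\nu_{C,D}(C)\bigr)\qquad(C\in\mathcal D),
\end{aligned}$$

and $Y_F^3=0$ for $F\notin\mathcal D$. All these quantities are linear in $\zeta$.

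When we sum over $F$, the $\nu$ terms cancel. By (2), what remains is

$$\sum_{F\in\mathcal W}Y_F=Z\qquad\text{for every }\zeta\in(\mathbb F_2^d)^{V(G)}.\tag{3}$$

Let $\mathcal K$ be the space of solutions of the following equations:

$$\zeta_{(E,F)}[\varnothing]=Y_F\qquad(E,F\in\mathcal W),\tag{4}$$

$$\nu_{C,D}(\varnothing)=\mu_{C\cup D}(D)-\mu(D)\qquad(C,D\in\mathcal D),\tag{5}$$

$$\sum_{D\in\mathcal D}B_D\,\mu(D)=0.\tag{6}$$

### 4.3 The codimension

Together, (4) and (5) are $k$ equations with values in $\mathbb F_2^d$. Equation (6) has values in $\mathbb F_2^{d'}$.

Sum the equations (4) with $E=\varnothing$ over all $F$. The result is $Z=\sum_FY_F$, which holds identically by (3). So one of these vector equations is redundant, and

$$\operatorname{codim}\mathcal K\le(k-1)d+d'.\tag{7}$$

Summing (4) over $F$ for an arbitrary $E$ also gives

$$\mu_E(\varnothing)=Z\qquad(\zeta\in\mathcal K,\ E\in\mathcal W).\tag{8}$$

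### 4.4 The neighbour condition

Fix a vertex $u=(\pi,a)$, and let $T$ be the scope of $\pi$. Suppose $\zeta\in\mathcal K$ vanishes on every neighbour of $u$. All other vertices of the part $\pi$ are neighbours of $u$, so $\zeta_u=\zeta_\pi[\varnothing]$. We must show that this is zero.

Every vertex on which $\zeta$ is nonzero has a view that agrees with $a$ on their common variables. Hence, for any part $\sigma$ and any subsets $R,S$ of its scope with $R\subseteq T$,

$$\zeta_\sigma[R\cup S]=a^R\,\zeta_\sigma[S].\tag{9}$$

Together with (8), this gives

$$\mu_E(R)=a^RZ\qquad(R\subseteq E\cap T).\tag{10}$$

Now let $C,D\in\mathcal D$ satisfy $C\cup D\subseteq T$. By (5), (10) and (9),

$$\nu_{C,D}(\varnothing)=a^DZ-a^DZ=0,\qquad \nu_{C,D}(C)=a^C\nu_{C,D}(\varnothing)=0.\tag{11}$$

If $\pi=\langle C,D\rangle$, then (11) already says that $\zeta_u=0$.

Otherwise $\pi=(E,F)$. Then $F\subseteq T$, and $\zeta_u=Y_F$ by (4). Each of the three summands vanishes.

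- By (10), $Y_F^1=\sum_{S\subseteq F}N_{F,S}\,a^SZ=N_F(a|_F)Z$. This is zero because $a|_F$ is a view.
- By (11), $Y_F^2=0$.
- If $F\notin\mathcal D$, then $Y_F^3=0$ by definition. If $F=C\in\mathcal D$, apply (9) with $R=C$, then (5), then (6):

$$Y_C^3=a^CA_C\sum_{D}B_D\bigl(\mu_{C\cup D}(D)-\nu_{C,D}(\varnothing)\bigr)=a^CA_C\sum_DB_D\,\mu(D)=0.$$

Thus $\zeta_u=0$ in every case. Lemma 5 and (7) now give

$$\Theta(G)\le h(G)\le k-1+\frac{d'}d=k-2^{-n}.\tag{12}$$

Since 3-SAT is NP-complete [6, 12], Theorem 1 follows. ∎

## 5. Spectral interpolation

Write $G\sqcup H$ for the disjoint union. Write $G\vee H$ for the join, which adds all edges between $G$ and $H$. Let $\overline K_m$ be the edgeless graph on $m$ vertices.

A *spectral point* is a nonnegative graph parameter $\varphi$ that is additive under $\sqcup$, multiplicative under $\boxtimes$, monotone under homomorphisms of complements, and satisfies $\varphi(K_1)=1$. We use three known facts.

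**(F1)** Both $h$ and $\vartheta$ are spectral points, bounded above by the fractional clique cover number. Moreover, $\Theta(G)=\min_\varphi\varphi(G)$, where the minimum is over all spectral points [3, 14, 21].

**(F2)** Every spectral point satisfies $\varphi(G\vee H)=\max\{\varphi(G),\varphi(H)\}$ [19, Prop. 4.3].

**(F3)** For each $\lambda\in[0,1]$, there is a spectral point $\psi_\lambda$ such that $\psi_\lambda(G)\le h(G)^\lambda\vartheta(G)^{1-\lambda}$ for every graph $G$. This follows from [19, Thms. 1.1–1.2] and is stated, for complements, in [20, Lemma 2.1].

Let $P$ be the graph on the 128 odd-weight vectors of $\mathbb F_2^8$, with distinct $x,y$ adjacent when $x\cdot y=1$. Let $Q$ be its complement. This pair and its bounds are taken from [20]; we include a short proof.

**Lemma 7.** We have $\alpha(P\boxtimes Q)\ge128$, and

$$h(P)=\vartheta(Q)=8,\qquad h(Q)=\vartheta(P)=16,$$

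$$\psi_\lambda(P)=2^{4-\lambda},\qquad\psi_\lambda(Q)=2^{3+\lambda}.$$

*Proof.* The diagonal is independent in $P\boxtimes Q$. So $\varphi(P)\varphi(Q)\ge128$ for every spectral point, and it suffices to prove the upper bounds. Those for $\psi_\lambda$ follow from the others by (F3).

The matrix $(x\cdot y)_{x,y}$ is 1-fitting for $P$ and has rank at most 8. So $h(P)\le8$.

Both graphs are vertex-transitive. Indeed, given $x$, choose $i$ with $x_i=0$ and put $v=x+e_i$. The map $z\mapsto z+(z\cdot v)v$ preserves dot products and sends $e_i$ to $x$. Coordinate permutations are also automorphisms.

The unit vectors form an 8-clique in $Q$. The set $e_8+\operatorname{span}(e_1+e_2,\,e_3+e_4,\,e_5+e_6)$ is an 8-clique in $P$. Averaging these cliques over automorphisms gives fractional clique covers of weight 16. Hence $h(Q),\vartheta(P)\le16$.

Finally, let $\Sigma$ be the real matrix with entries $(-1)^{x\cdot y}$, and let $\Pi$ be the permutation matrix of the involution $x\mapsto x+\mathbf 1$. Character orthogonality gives $\Sigma^2=128(I-\Pi)$. So $\Sigma$ vanishes where $\Pi=1$, and has eigenvalues in $\{\pm16\}$ where $\Pi=-1$. The symmetric matrix $8\Pi-\Sigma$ therefore has largest eigenvalue 8. Its entries equal 1 whenever $x\cdot y=1$, that is, on the diagonal and on the non-edges of $Q$. Lovász's eigenvalue characterization [14, Thm. 3] gives $\vartheta(Q)\le8$. ∎

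### Proof of Theorem 2

**A fixed auxiliary graph.** Put $L=3r$, $c=128^{L(r-1)}$ and $b=128^{L(r-2)}$. Define

$$J_1=P^{2L(r-1)},\qquad J_2=\overline K_b\boxtimes Q^{2L},\qquad J=J_1\vee J_2.$$

With $\psi=\psi_{1/2}$, Lemma 7 gives the following values.

| | $h$ | $\vartheta$ | $\psi$ |
|---|---|---|---|
| $J_1$ | $c\,2^{-L(r-1)}$ | $c\,2^{L(r-1)}$ | $c$ |
| $J_2$ | $c\,2^{L}$ | $c\,2^{-L}$ | $c$ |

By (F2), $\psi(J)=c$, although both $h(J)$ and $\vartheta(J)$ are at least $2^Lc$.

The power $J^r$ contains $J_1\boxtimes J_2^{r-1}$ as an induced subgraph. Hence

$$\alpha(J^r)\ge b^{r-1}\,128^{2L(r-1)}=c^r.\tag{13}$$

For $1\le i<r$, the vertices of $J^i$ split into $2^i$ induced subgraphs of the form $J_1^u\boxtimes J_2^{i-u}$. On such a subgraph, $h=c^i2^{L(i-ru)}$ and $\vartheta=c^i2^{-L(i-ru)}$. Since $i\ne ru$, one of these values is at most $c^i2^{-L}$. Therefore

$$\alpha(J^i)\le2^{i-L}c^i\qquad(1\le i<r).\tag{14}$$

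**The reduction.** Take $G$ and $k$ from Theorem 1, and set

$$m=kc/2,\qquad H=G\boxtimes J,\qquad X=H\vee\overline K_m.$$

For fixed $r$, this takes polynomial time. By (F1) and (F2),

$$\Theta(X)\le\psi(X)=\max\{c\,\psi(G),\,m\}.$$

If $\Phi$ is satisfiable, then $\psi(G)\le k$, while (13) gives $\alpha(X^r)\ge k^rc^r$. So $\Theta(X)=\alpha(X^r)^{1/r}=2m$.

If $\Phi$ is unsatisfiable, then (12) and (F3) give

$$\psi(G)\le\sqrt{(k-2^{-n})k}\le k-2^{-n-1}.$$

Since $c\ge2$ and $m\ge1$, it follows that $\Theta(X)\le2m-2^{-n}$.

**The first $r-1$ powers.** The graph $G^i$ is covered by $k^i$ cliques, so (14) gives

$$\alpha(H^i)\le k^i\alpha(J^i)\le4^i2^{-L}m^i\qquad(1\le i<r).$$

Fix $1\le j<r$ and an independent set $\mathcal S$ in $X^j$. For $U\subseteq[j]$, let $\mathcal S_U$ consist of the words of $\mathcal S$ whose letters lie in $H$ exactly at the positions in $U$. For $U\neq\varnothing$, let $\mathcal B_U$ be the set of words in $V(\overline K_m)^j$ that agree outside $U$ with some word of $\mathcal S_U$. Let $\mathcal B$ be the union of the sets $\mathcal B_U$.

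The words of $\mathcal S_U$ with prescribed letters outside $U$ form an independent set in $H^{|U|}$. Each prescription that occurs contributes $m^{|U|}$ words to $\mathcal B_U$. Hence

$$|\mathcal S_U|\le\alpha(H^{|U|})\,\frac{|\mathcal B_U|}{m^{|U|}}\le4^{|U|}2^{-L}|\mathcal B|.$$

Because $X$ is a join, each word of $\mathcal B$ is adjacent to a word of $\mathcal S$. So $|\mathcal S_\varnothing|\le m^j-|\mathcal B|$. Summing over $U$ and using $5^j\le2^L$, we obtain

$$|\mathcal S|\le m^j-|\mathcal B|+5^j2^{-L}|\mathcal B|\le m^j.$$

The independent set $V(\overline K_m)^j$ attains this bound. ∎

### Proof of Corollary 3

Take $G$ and $k$ from Theorem 1, noting that $k\ge32$. Let $C_5$ be the five-cycle, so that $\Theta(C_5)=\vartheta(C_5)=\sqrt5$ [14] and $h(C_5)\le5/2$. Put

$$X=G\vee(C_5\sqcup\overline K_{k-3})\vee(P\sqcup\overline K_{k-16}).$$

By (F2) and Lemma 7, $\vartheta(X)=k$. If $\Phi$ is satisfiable, then $\alpha(X)=\Theta(X)=k$. If it is unsatisfiable, then (F1), (F2) and (12) give

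$$k-1<k-3+\sqrt5\le\Theta(X)\le h(X)\le\max\{k-2^{-n},\,k-\tfrac12,\,k-8\}<k.$$

In that case $\Theta(X)$ is not an integer, and it equals neither $\alpha(X)$ nor $\vartheta(X)$.

For the last assertion, join $G$ to a complete graph on $\lceil(n+2)^{1/\varepsilon}\rceil$ vertices. By (F1) and (F2), the capacity is unchanged. The permitted error is now at most $2^{-n-2}$, which distinguishes the two cases of Theorem 1. ∎

### Proof of Theorem 4

Choose a rational $t\in[8,16]$ with $t-q\in\mathbb Z$. Choose a positive integer $b$ such that $m=128b/t$ is an integer and $m\ge t$. Put

$$X=P\sqcup\bigl((\overline K_b\boxtimes Q)\vee\overline K_m\bigr).$$

Let $\varphi$ be any spectral point, and write $p=\varphi(P)$. Since $\varphi(Q)\ge128/p$, we have

$$\varphi(X)\ge p+\max\{mt/p,\,m\}.$$

If $p\ge t$, the right side is at least $t+m$. If $p<t$, the same bound holds, because

$$p+\frac{mt}p-(t+m)=\frac{(t-p)(m-p)}p\ge0.$$

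By Lemma 7, the spectral point $\psi_\lambda$ with $2^{4-\lambda}=t$ attains the value $t+m$. So (F1) gives $\Theta(X)=t+m$.

Adding an isolated vertex increases every spectral value by 1, and hence increases $\Theta$ by 1. This proves the general statement.

For $t=32/3$, $b=1$ and $m=12$, the graph is $P\sqcup(Q\vee\overline K_{12})$. It has 268 vertices and capacity $68/3$. ∎
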